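\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Amp}{Ample}
\DeclareMathOperator{\SAmp}{SAmple}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Mb}[1]{\overline{M}_{0,#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
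\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\subjclass[2020]{Primary 14E30; Secondary 14H10, 14J42, 14L24.}
\keywords{Mori chamber decomposition, small modification, moduli of rational curves, cone conjecture, GIT-fan}

\begin{document}
\title[Mori chambers of $\overline{M}_{0,n}$ up to symmetry]{The Mori chambers of $\overline{M}_{0,n}$ are finite up to symmetry if and only if $n\le 7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a computation of B\"ohm, Keicher and Ren, the Mori chambers of $\Mov(\Mb6)$ form $249\,604$ orbits. We determine all $n$ for which such a finite list exists: $\Mb n$ has finitely many small $\QQ$-factorial modifications up to isomorphism if and only if $n\le7$. For $n=7$, the whole effective cone is covered by infinitely many Mori chambers, which form finitely many orbits under pseudo-automorphisms. For $n=6$, we describe the decomposition by explicit linear forms and extend it from the movable to the effective cone.
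\end{abstract}
\maketitle

\section{Introduction}

Hu/Keel~\cite{HK} organized the birational models of a projective variety by convex cones of divisor classes, the \emph{Mori chambers}. The chambers inside the movable cone correspond to the small $\QQ$-factorial modifications. Two such modifications are isomorphic varieties precisely if their chambers lie in one orbit of the group $\PsAut$ of pseudo-automorphisms. For the moduli space $\Mb6$ of stable six-pointed rational curves, this group is $S_6$. Using the Cox ring~\cite{Ca,BeMa} and a symmetric GIT-fan algorithm, B\"ohm/Keicher/Ren~\cite[Theorem~1.1]{BKR} found that $\Mov(\Mb6)$ has $176\,512\,180$ chambers in $249\,604$ orbits. They left open the decomposition of the effective cone.

For more points, the Cox ring is not finitely generated. Castravet/Tevelev~\cite{CT} proved this for $n\ge134$. The bound was lowered to $10$ in~\cite{GK,HKL}, to $8$ by Mullane~\cite{Mu}, and to $7$ by Braun~\cite{Br}. The last two papers show that the pseudoeffective cone is not polyhedral. These results do not decide whether there are finitely many chambers \emph{up to symmetry}, since the symmetry group may be infinite. We treat the following two questions:
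\begin{itemize}[leftmargin=*]
\item For which $n$ do the Mori chambers of $\Mov(\Mb n)$ form finitely many orbits?
\item For these $n$, how does the decomposition extend to the effective cone?
\end{itemize}
We work over $\CC$. The first question has the following answer.

\begin{theorem}\label{thm:main}
The variety $\Mb n$ has finitely many small $\QQ$-factorial modifications up to isomorphism if and only if $n\le7$. More precisely, the numbers of Mori chambers in $\Mov(\Mb n)$ and of their orbits under $\PsAut(\Mb n)$ are as follows, where the column $n=6$ is taken from~\cite{BKR}:
\[
\begin{array}{l|cccc}
n&\le5&6&7&\ge8\\\hline
\text{chambers}&1&176\,512\,180&\infty&\infty\\
\text{orbits}&1&249\,604&\text{finite}&\infty
\end{array}
\]
For each fixed $n\ge8$, the exponent of the finite group $\Cl(W)/\Pic(W)$ is unbounded as $W$ runs through the small $\QQ$-factorial modifications of $\Mb n$.
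\end{theorem}

Both new columns rest on the next result, which answers the second question for $n=7$.

\begin{theorem}\label{thm:seven}
Let $X=\Mb7$.
\begin{enumerate}[label=\rm(\roman*),leftmargin=*]
\item The Mori chambers cover $\Eff(X)$, and every rational pseudoeffective class is effective. For all effective divisors $L_1,\dots,L_r$, the ring $\bigoplus_{m\in\ZZ_{\ge0}^r}H^0(X,\sum m_iL_i)$ is finitely generated.
\item The Mori chambers of $\Eff(X)$ form finitely many $\PsAut(X)$-orbits. Up to isomorphism, only finitely many varieties occur as $\Proj$ of the section ring of a divisor on $X$.
\item Each of $\Mov(X)$ and $\Eff(X)$ is the union of the $\PsAut(X)$-translates of one rational polyhedral cone. In particular, the extremal rays of $\Eff(X)$ form finitely many orbits.
\end{enumerate}
\end{theorem}

For $n=6$, Theorem~\ref{thm:six} shows, without a computer, that the fan of~\cite{BKR} is cut out by $45$ explicit hyperplanes. It also describes all Mori chambers of $\Eff(\Mb6)$. We do not count the latter chambers, and we do not determine the finite number of orbits for $n=7$.

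Our starting point for Theorem~\ref{thm:seven} is the discovery of Braun~\cite{Br}, building on work of Mukai, that a triple cover of $\Mb7$ is birational to the Hilbert square of a K3 surface. That there are infinitely many chambers for $n=7$ is an easy consequence of his construction. For the finiteness, we transfer Markman's theorem~\cite{Ma} on the movable cone of the Hilbert square from Picard number $21$ to Picard number $42$. The method of lifting along a crepant contraction is due to Xu~\cite[Theorem~1.3]{Xu}, who assumes the existence of minimal models and non-vanishing. His unconditional theorem needs $\kappa(-K)\ge\dim-2$, whereas $\kappa(-K_{\Mb7})=0$. We obtain the missing input from Lagrangian fibrations. For finite quotients and for the passage to the effective cone, compare Gachet~\cite{Ga} and Gachet/Lin/Stenger/Wang~\cite{GLSW}. For $n\ge8$, we use Theorem~\ref{thm:seven} to modify $\Mb n$ over the locus where six points collide.

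Section~\ref{sec:chambers} fixes notation and lists what we need from the minimal model program. Section~\ref{sec:six} treats $\Mb6$. In Section~\ref{sec:symm}, we construct the symmetries of $\Mb7$, and in Section~\ref{sec:seven} we use them to prove Theorem~\ref{thm:seven}. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:eight}.

\section{Mori chambers}\label{sec:chambers}

This section collects definitions from~\cite{HK} and four known results. Let $X$ be a normal projective $\QQ$-factorial variety with $h^1(\mathcal O_X)=0$. We write $\Eff(X)$, $\Mov(X)$ and $\SAmp(X)$ for the convex cones in the real vector space $N^1(X)$ generated by the effective, movable and semiample divisors. They need not be closed. The \emph{ample model} of an effective $\QQ$-divisor with finitely generated section ring is the rational map from $X$ to $\Proj$ of this ring.

A \emph{model} of $X$ is a birational map $f\colon X\dashrightarrow X'$ to a normal projective $\QQ$-factorial variety such that $f^{-1}$ contracts no divisor. It is a \emph{small modification} if $f$ contracts no divisor either. The \emph{Mori chamber} of $f$ is the full-dimensional cone
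\[
\lambda(f)\ :=\ f^*\SAmp(X')+\cone(E\mid E\text{ a prime divisor contracted by }f).
\]
Every rational class in the interior of $\lambda(f)$ has ample model $f$, so distinct chambers have disjoint interiors. The intersection $\lambda(f)\cap\Mov(X)$ is the face $f^*\SAmp(X')$. Thus $\lambda(f)\subseteq\Mov(X)$ if and only if $f$ is small.

Let $(X,\Theta)$ be a projective $\QQ$-factorial klt pair of dimension four, with real coefficients. We use the following facts.
\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item\label{M1} If $X\to U$ is a morphism to a normal projective variety and $K_X+\Theta$ is pseudoeffective over $U$, then the pair has a log minimal model over $U$ (Shokurov, see~\cite{Bi1}).
\item\label{M2} Every $(K_X+\Theta)$-negative extremal ray is spanned by a curve of degree at least $-8$. In a rational polytope of klt boundaries, those $\Theta$ with $K_X+\Theta$ nef form a rational polytope (Kawamata and Shokurov, see~\cite[Section~3]{Bi2}).
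\item\label{M3} If $\Theta$ is big and $K_X+\Theta$ is nef, then $K_X+\Theta$ is semiample~\cite[Corollary~3.9.2]{BCHM}.
\item\label{M4} Suppose that $\Theta$ is rational, that $K_X+\Theta$ is nef, and that a general point of $X$ lies on a curve on which $K_X+\Theta$ has degree zero. Then $K_X+\Theta$ is semiample. Indeed, its nef dimension is at most three, and Ambro~\cite[Theorem~4.3]{Am} reduces the statement to the log minimal model program and log abundance in that dimension~\cite{KMM}.
\end{enumerate}

The boundary divisors of $\Mb n$ are denoted by $D_I=D_{I^c}$. The one-dimensional boundary strata are called \emph{F-curves}. By Bruno/Mella~\cite{BrMe}, we have $\Aut(\Mb n)=S_n$ for $n\ge5$.

\section{The Mori chamber decomposition of $\Eff(\Mb6)$}\label{sec:six}

In this section, $M:=\Mb6$ and $K:=K_M$. We describe all Mori chambers of $M$ in terms of the complete graph on the six markings.

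\begin{construction}\label{con:forms}
Let $e$ run through the $15$ edges of this graph, $\pi$ through the $10$ unions of two disjoint triangles, and $s$ through the $15$ perfect matchings. By Castravet~\cite{Ca}, the Cox ring of $M$ is generated by the sections of $40$ divisors: the boundary divisors $D_e$, $D_\pi$ and the Keel--Vermeire divisors $Q_s$. In a Kapranov basis one reads off
\[
2D_\pi\ \sim\ -K-\sum_{e\in\pi}D_e,\qquad Q_s\ \sim\ -K-\sum_{e\in s}D_e .
\]
So every class can be written uniquely as $D=-tK-\sum a_eD_e$. For a set $G$ of edges, put $a(G):=\sum_{e\in G}a_e$. We attach $110$ linear forms to the $40$ divisors:
\[
\begin{array}{l|ll}
D_e& a_e\ \text{ and }\ t+a_e-a(Y)& Y\text{ one of the four $3$-stars on the vertices outside }e,\\
D_\pi& t-a(T)& T\text{ one of the two triangles of }\pi,\\
Q_s& 2t-a(s).
\end{array}
\]
Inserting the above classes shows that each form is negative on its own divisor and non-negative on the other $39$.

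For a face $F$ of the cone on which all forms are non-negative, let $\mathcal E(F)$ be the set of divisors with at least one form vanishing on $F$. Call $F$ \emph{admissible} if $\dim F+|\mathcal E(F)|=16$ and there is an $N\in\cone(\mathcal E(F))$ on which all forms vanishing on $F$ are negative.
\end{construction}

\begin{theorem}\label{thm:six}
In the setting of Construction~\ref{con:forms}, the following hold.
\begin{enumerate}[label=\rm(\roman*),leftmargin=*]
\item $\Mov(M)$ is the cone on which the $110$ forms are non-negative.
\item Its Mori chamber decomposition is the subdivision by the $45$ hyperplanes $a_e=a_f+a_g$, where $\{e,f,g\}$ is a perfect matching.
\item The Mori chambers of $\Eff(M)$ are exactly the cones $\mu+\cone(\mathcal E(F))$, where $F$ is an admissible face and $\mu\subseteq F$ is a cone of this subdivision with $\dim\mu=\dim F$.
\end{enumerate}
\end{theorem}

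\begin{proof}
For each Cox ring generator, a movable divisor has a monomial section not involving that generator. So all forms are non-negative on $\Mov(M)$.

\emph{Step 1: the flops.} We have $-5K\sim2\sum D_e+\sum D_\pi$. On $D_\pi\cong\PP^1\times\PP^1$, the class $-K$ restricts to $\mathcal O(1,1)$. On $D_e\cong\Mb5$, it restricts to the fibre class of the conic bundle that forgets the node. Hence $-K$ is nef and big, and it defines a birational morphism $M\to\overline M$; classically, $\overline M$ is the Igusa quartic, compare~\cite{Moon}. Since $M_{0,6}$ is affine, the contracted curves are the smooth fibres of the conic bundles and the $45$ curves $D_f\cap D_g$, where $\{e,f,g\}$ is a perfect matching. The class $D$ has degree $2a_e$ on a fibre in $D_e$ and degree $a_f+a_g-a_e$ on $D_f\cap D_g$. The latter curve has normal bundle $\mathcal O(-1)^2$.

Let $a\in\RR_{>0}^{15}$ lie on none of the $45$ hyperplanes. At most one curve per matching has negative degree, and curves from different matchings are disjoint. Flop all negative curves. If $D_f\cap D_g$ is flopped, then the new curve has degree $a_e-a_f-a_g>0$, and the other two curves of the matching get degrees $2a_f$ and $2a_g$. So $D$ becomes ample over $\overline M$. We obtain a smooth projective small modification $M_a$ with $-K$ nef and big. Its nef cone over $\overline M$ is the closed region $R_a$ of the arrangement in $\{a_e\ge0\text{ for all }e\}$ that contains $D$.

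\emph{Step 2: the $K$-negative rays.} For (i) and (ii), it now suffices to show that each $K$-negative extremal ray of $M_a$ is a non-negative combination of the $110$ forms. Indeed, $\Nef(M_a)$ is then the part of $R_a$ on which these forms are non-negative.

By Mori~\cite{Mo}, the ray is spanned by a curve $C$, with $d:=-K\cdot C$, of one of two kinds. Either $C$ is a general fibre of a conic bundle and $d=2$, or $C$ sweeps out the exceptional divisor $E$ of a contraction. In the second case $E$ is one of the $40$ divisors, and $(d,E\cdot C)=(1,-1)$ unless $E\cong\PP^2$, where it is $(2,-1)$ or $(1,-2)$. In both cases, $C$ is non-negative on all prime divisors other than $E$. If $E\cong\PP^2$, then $E$ is some $Q_s$, because the image in $\overline M$ of $D_e$ is a curve and that of $D_\pi$ has normalization $\PP^1\times\PP^1$.

View $m_e:=D_e\cdot C$ as edge multiplicities of a graph $m$. Then
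\[
D\cdot C=dt-\sum m_ea_e,\qquad 2D_\pi\cdot C=d-m(\pi),\qquad Q_s\cdot C=d-m(s).
\]

If $E=D_\pi$, then $m(\pi)=3$, while $m(s)\le1$ for all $s$ and $m(\pi')\le1$ for $\pi'\ne\pi$. So $m$ is simple, and any two of its edges span a triangle of $\pi$. Thus $m$ is such a triangle $T$, and $D\cdot C=t-a(T)$.

If $E=Q_s$, then $m(s)>d\ge m(\pi)$ for all $\pi$. Any two edges lie in a common $\pi$, so $d=2$ and each edge of $s$ has multiplicity one. Every other edge lies in some $\pi$ together with two edges of $s$. Hence $D\cdot C=2t-a(s)$.

If $E=D_{12}$, then $d=1$ and $m_{12}=-1$. By parity, $m(\pi)=1$ for the six $\pi$ not containing $12$. Index these by the pair $J\subseteq\{3,4,5,6\}$ that forms a triangle with $1$. For $j,k\ge3$, the edge $1j$ lies in those with $j\in J$, the edge $2j$ in those with $j\notin J$, and $jk$ in those where $J$ or its complement is $\{j,k\}$. So the remaining edges of $m$ are a pair $1j,2j$, or a triangle or a $3$-star on $\{3,4,5,6\}$. The triangle would give $m(\pi)=2$ for some $\pi$, which is impossible. The star gives a form of $D_{12}$. The pair gives $D\cdot C=(t-a(T))+2a_{12}$, where $T$ is the triangle $12j$.

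In the conic bundle case, $m(\pi)\in\{0,2\}$ and $m(s)\le2$. Each edge lies in four $\pi$, so the number $|m|$ of edges is at most $5$. If $|m|\le2$, we are done, since $t$ and $t-a_e$ are non-negative combinations of the forms. Otherwise $m$ is simple. The degree sum over any three vertices is congruent to $|m|-m(\pi)$ modulo $2$ for the corresponding $\pi$. So all degrees have the parity of $|m|$. Thus $m$ is a perfect matching, a $4$-cycle, a $5$-star, or a tree with two trivalent vertices. The first has $m(s)=3$ for some $s$, and the last has $m(\pi)=4$ for some $\pi$. A $4$-cycle is covered by two triangles, which settles that case. The $5$-star with centre $3$ gives the sum of $t+a_{12}-a_{34}-a_{35}-a_{36}$ and the form of the triangle $123$. This proves (i) and (ii).

\emph{Step 3: the effective cone.} By~\cite[Proposition~1.11]{HK}, every model of $M$ is a birational morphism $h\colon M_a\to M'$ belonging to a cone $\mu$ of the subdivision that contains big classes. Take any such $\mu$ and its morphism $h$. Let $P$ be a class in the relative interior of $\mu$, and let $F$ be the smallest face of $\Mov(M)$ containing $P$.

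One of the $40$ divisors $E$ is contracted by $h$ if and only if $P+\varepsilon E\notin\Mov(M)$ for small $\varepsilon>0$. Indeed, if $E$ is contracted, then it is a fixed component of $P+\varepsilon E$. If it is not, then $P$ is the sum of an ample class and an effective divisor not containing $E$, so $E$ is not fixed, and no other divisor can be. Hence $h$ contracts exactly $\mathcal E(F)$, and
\[
\dim\mu\ =\ \operatorname{rk}\Pic(M')\ \le\ \operatorname{rk}\Cl(M')\ =\ 16-|\mathcal E(F)|.
\]
This also applies to a cone of maximal dimension in $F$. So $M'$ is $\QQ$-factorial if and only if $\dim\mu=\dim F=16-|\mathcal E(F)|$. In that case there is an effective exceptional $N$ with $P-\varepsilon N$ ample on $M_a$, so $F$ is admissible. Conversely, let $F$ be admissible and let $P$ lie in its relative interior. Then $P-\varepsilon N$ is interior to $\Mov(M)$, so $P$ is big. This proves (iii).
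\end{proof}

\begin{example}
The ray $a=0$ is admissible, with $\mathcal E(F)$ consisting of the fifteen $D_e$. Its model is the Igusa quartic. The ray through the class with $t=3$ and all $a_e=1$ is a face with $|\mathcal E(F)|=10$, so it is not admissible. It gives the Segre cubic, which is not $\QQ$-factorial.
\end{example}

\begin{remark}\label{rem:six}
A pseudo-automorphism of $M$ fixes $K$ and permutes the exceptional divisors $D_e$ of $M\to\overline M$. So it fixes the ample class $-4K-\sum D_e$, and $\PsAut(M)=S_6$. The number $110$ agrees with the number of facets found in~\cite[Section~6]{BKR}.
\end{remark}

\section{Symmetries of $\Mb7$}\label{sec:symm}

From now on, $X:=\Mb7$. Let $B:=\sum D_{ij}$ be the sum of the $21$ boundary divisors indexed by pairs, and put $\Delta:=\frac13B$. In this section, we relate $X$ to a hyperk\"ahler fourfold.

\begin{construction}
Consider the triple cover $w^3=u(u-1)v(v-1)$ of $\PP^1\times\PP^1$. It has nine $A_2$-points. Its minimal resolution is a K3 surface $S$ with symplectic form $du\wedge dv/w^2$. The deck group $\mu_3$ acts on the Hilbert square $Z:=S^{[2]}$, and we put $Y:=Z/\mu_3$. The fixed locus in $Z$ is isotropic, so $Z\to Y$ is \'etale in codimension one. The classes of the two rulings and of the $18$ exceptional curves on $S$ are independent and invariant. Hence $N^1(Y)=N^1(Z)$, and this space has dimension $21$.
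\end{construction}

The first assertion below is due to Braun~\cite[Theorems~3.1 and~4.1, Lemma~5.1]{Br}, who passes through the lines on a cubic fourfold. We include a direct proof.

\begin{proposition}\label{prop:braun}
There is a model $\varphi\colon X\dashrightarrow Y$ that contracts exactly the $D_{ij}$. Moreover, there is a rational $3$-canonical form $\Omega$ with divisor $-B$ on $X$ and divisor $0$ on $Y$. The prime divisors of $X$ are exactly the divisorial valuations $E$ with $\ord_E\Omega\le0$.
\end{proposition}

\begin{proof}
Let $\mathbb T$ be the four-dimensional torus of all $(a,b)\in(\CC^*)^3\times(\CC^*)^3$ with $a_1a_2a_3=b_1b_2b_3=:e$, modulo common scaling. Let $\eta$ be an invariant volume form on $\mathbb T$. Put
\[
P(z):=\prod(z-a_i),\qquad Q(z):=\prod(z-b_i),\qquad P(z)-Q(z)=:Az(z-x),
\]
and $\delta(a):=\prod_{i<j}(a_i-a_j)$.

Consider $\alpha\colon\mathbb T\dashrightarrow M_{0,7}$, $(a,b)\mapsto(a,b,x)$. For general points $p_1,\dots,p_7$, the pencil spanned by $p_1+p_2+p_3$ and $p_4+p_5+p_6$ has a unique member $p_7+z_1+z_2$. A preimage under $\alpha$ is the same as a coordinate, up to scaling, with $\{z_1,z_2\}=\{0,\infty\}$. So $\alpha$ is birationally the quotient by the inversion of $\mathbb T$.

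Let $u(z)$ and $v(z)$ be the M\"obius functions that send $a$ and $b$, respectively, to $(0,1,\infty)$. With $g(u):=u(u-1)$, we have $g(u(0))/g(u(\infty))=e/a_3^3$, and likewise for $v$. Hence
\[
(u_1,v_1):=(u(0),v(\infty)),\qquad(u_2,v_2):=(u(\infty),v(0)),\qquad w_1/w_2:=b_3/a_3
\]
defines a map $\beta\colon\mathbb T\dashrightarrow(S\times S)/\mu_3$. It is birational: the $u_i$ determine $a$ up to scale, the $v_i$ determine $b$ up to scale, and $w_1/w_2$ fixes the relative scale. The inversion exchanges the two factors $S$. This gives a birational map $\varphi\colon X\dashrightarrow Y$.

The cube of the volume form of $Z$ descends to the form
\[
\Omega_Y=\frac{(du_1\,du_2\,dv_1\,dv_2)^3}{\bigl(g(u_1)g(u_2)g(v_1)g(v_2)\bigr)^2}
\]
with divisor $0$ on $Y$. For $a_3=1$ we have $u_2=(a_2-1)/(a_2-a_1)$ and $u_1=a_1u_2$, so $du_1\,du_2=g(u_2)\,da_1\,da_2/(a_1-a_2)$. Therefore
\[
\frac{(du_1\,du_2)^3}{(g(u_1)g(u_2))^2}=\pm\frac e{\delta(a)}\Bigl(d\log\frac{a_1}{a_3}\ d\log\frac{a_2}{a_3}\Bigr)^3 .
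\]
The same holds for $v$ and $b$. So $\beta^*\Omega_Y$ is a constant multiple of $e^2\eta^3/(\delta(a)\delta(b))$.

Let $\theta$ be the contraction of $dx_1\cdots dx_7$ with the vector fields $\xi_k=\sum x_i^k\partial_i$ for $k=0,1,2$. The form $\Omega:=\theta^3/\prod_{i<j}(x_i-x_j)$ descends to $X$. Its order along $D_I$ is $3(|I|-2)-\binom{|I|}2$, so its divisor is $-B$. The points $(a,b,x)$ satisfy $F_1:=P(0)-Q(0)=0$ and $F_2:=P(x)-Q(x)=0$. On this locus,
\[
\xi_0F_1=Ax,\qquad\xi_0F_2=0,\qquad\xi_2F_2=-AP(x),\qquad\partial_xF_2=Ax .
\]
The residue form $dx_1\cdots dx_7/(dF_1\,dF_2)$, contracted with $\xi_1$, is thus $e\eta/(Ax)$ up to a constant. Contraction with $\xi_0$ and $\xi_2$ contributes the determinant $\pm A^2xP(x)$. So $\theta$ restricts to a constant multiple of $AP(x)e\eta$. Since $\prod Q(a_i)=A^3eP(x)$, the product of all differences is $\pm\delta(a)\delta(b)A^3eP(x)^3$. Hence $\alpha^*\Omega$ is a constant multiple of $e^2\eta^3/(\delta(a)\delta(b))$ as well, and $\Omega$ is a constant multiple of $\Omega_Y$.

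The log discrepancy of a valuation $E$ for $(X,\Delta)$ is $1+\frac13\ord_E\Omega$. As $B$ has simple normal crossings, it is at least $\frac43$ if $E$ is exceptional over $X$. This proves the last assertion. It follows that $\varphi$ is a model and contracts every $D_{ij}$. Since the Picard numbers are $42$ and $21$, it contracts nothing else.
\end{proof}

In particular, $(X,\Delta)$ is klt with $K_X+\Delta\sim_\QQ0$, and the same holds for its image on any model. We write $p\colon N^1(X)\to N^1(Y)=N^1(Z)$ for the push-forward. Its kernel is spanned by the $D_{ij}$, and it maps $\Mov(X)$ into $\Mov(Z)$.

\begin{lemma}\label{lem:gamma}
The group $\Bir(Z)$ acts on $X$ by pseudo-automorphisms, and $p$ is equivariant. The image $\Gamma\subseteq\PsAut(X)$ is infinite.
\end{lemma}

\begin{proof}
The group $\Bir(Z)$ preserves the three summands of $H^2(Z,\CC)=N^1(Z)_\CC\oplus H^{2,0}\oplus H^{0,2}$, and $\mu_3$ acts on each of them by scalars. A birational self-map acting trivially on $H^2(Z,\CC)$ fixes an ample class, so it is an automorphism, and then it is the identity by~\cite[Proposition~10]{Be}. Thus $\mu_3$ is central in $\Bir(Z)$. Consequently, $\Bir(Z)/\mu_3$ acts faithfully on $\CC(Y)=\CC(X)$, and it preserves $\Omega$ up to scalars. By Proposition~\ref{prop:braun}, it permutes the prime divisors of $X$ and, among them, the $D_{ij}$. Finally, a K3 surface of Picard number $20$ has infinitely many automorphisms~\cite{SI}.
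\end{proof}

We need three facts on $Z$.
\begin{enumerate}[label=(Z\arabic*),leftmargin=*]
\item\label{Z1} There is a rational polyhedral cone $\Pi\subseteq\overline{\Mov}(Z)$ whose $\Bir(Z)$-translates cover $\Mov(Z)$, see~\cite[Theorem~6.25]{Ma}.
\item\label{Z2} A non-zero rational class in $\overline{\Mov}(Z)$ is big or isotropic for the Beauville--Bogomolov form~\cite[Section~4]{Bo}. In the isotropic case, it is pulled back from an ample class under a Lagrangian fibration of a smooth small modification of $Z$, see~\cite[Theorem~1.5]{BM} or~\cite[Corollary~1.1]{Mat}.
\item\label{Z3} Every rational pseudoeffective class on $Z$ is effective. This follows from \ref{Z2} and the rationality of the divisorial Zariski decomposition~\cite[Section~4]{Bo}.
\end{enumerate}

\section{The Mori chamber decomposition of $\Eff(\Mb7)$}\label{sec:seven}

In this section, we prove Theorem~\ref{thm:seven}. Since every $D_{ij}$ occurs in $\Delta$, the boundary can be perturbed in all directions of $\ker(p)$.

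\begin{lemma}\label{lem:adjoint}
Let $L\in N^1(X)$ be rational with $p(L)$ pseudoeffective, and let $f\colon X\dashrightarrow X'$ be a model. For small rational $\varepsilon>0$, there is a rational klt boundary $\Theta$ on $X'$ with $K_{X'}+\Theta\sim_\QQ\varepsilon f_*L$. If $p(L)$ is big, then $\Theta$ can be chosen big.
\end{lemma}

\begin{proof}
By \ref{Z3}, we have $L\sim_\QQ G+\sum c_{ij}D_{ij}$ with $G\ge0$ and $c_{ij}\in\QQ$. Take
\[
\Theta:=f_*\bigl(\Delta+\varepsilon G+\varepsilon\textstyle\sum c_{ij}D_{ij}\bigr).
\]
If $p(L)$ is big, then $G+cB\ge\varphi^*\varphi_*G$ is big for large $c$. Its image on $X'$ has the same support as $\Theta$.
\end{proof}

\begin{lemma}\label{lem:semiample}
On every model $f\colon X\dashrightarrow X'$, every nef $\QQ$-divisor $N$ is semiample.
\end{lemma}

\begin{proof}
The class $L:=f^*N$ is a limit of movable classes, so $p(L)\in\overline{\Mov}(Z)$. Write $\varepsilon N\sim_\QQ K_{X'}+\Theta$ as in Lemma~\ref{lem:adjoint}. If $p(L)$ is big, then \ref{M3} applies.

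Otherwise, \ref{Z2} gives a smooth small modification $Z'$ of $Z$ and a fibration of $Z'$ with positive-dimensional fibres on which $p(L)$ is trivial. For $p(L)=0$, take the map to a point. The generically finite map $h\colon Z'\dashrightarrow X'$ is defined outside a set of codimension at least two. Since every prime divisor of $Y$ is one of $X$, we have $h^*N=p(L)$. A general complete intersection curve in a general fibre avoids the indeterminacy locus, so its image has $N$-degree zero. These images pass through a general point of $X'$, and \ref{M4} applies.
\end{proof}

The next argument follows~\cite[Lemma~7.1]{BCHM}, with Lemma~\ref{lem:semiample} in place of the bigness of the boundary.

\begin{lemma}\label{lem:finite}
Let $X'$ be a model of $X$, let $X'\to U$ be a morphism to a normal projective variety, and let $\mathcal P$ be a polytope of klt boundaries on $X'$. Then there are finitely many models of $X'$ over $U$ such that each $\Theta\in\mathcal P$ with $K+\Theta$ pseudoeffective over $U$ has one of them as a log minimal model over $U$.
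\end{lemma}

\begin{proof}
We use induction on $\dim\mathcal P$, starting from \ref{M1}. The boundaries in question form a compact set, so it suffices to treat a neighbourhood of one of them, say $\Theta_0$. Pass to a log minimal model of $\Theta_0$ over $U$. Being klt and the strict increase of the discrepancies of the contracted divisors are open conditions. So, after shrinking $\mathcal P$, we may assume that $K+\Theta_0$ is nef over $U$.

Let $H$ be the pullback of an ample Cartier divisor on $U$. The class $K+\Theta_0+8H$ is again the log canonical class of a klt pair. By \ref{M2}, it is nef and a convex combination of nef $\QQ$-divisors. So it is semiample by Lemma~\ref{lem:semiample}. Thus $K+\Theta_0+9H$ is the pullback of an ample $\RR$-divisor under a contraction $X'\to U_0$ over $U$. Choose $r>0$ such that this ample divisor has degree at least $r$ on all curves of $U_0$.

Write a boundary $\Theta\ne\Theta_0$ of $\mathcal P$ as $(1-t)\Theta_0+t\Theta_1$, with $\Theta_1$ in a face not containing $\Theta_0$. Over $U_0$, we have $K+\Theta\equiv t(K+\Theta_1)$. By induction, finitely many models provide log minimal models over $U_0$ for all relevant $\Theta_1$, and hence for $\Theta$. Suppose that, on such a model, $K+\Theta$ is negative on an extremal ray over $U$. This ray is $(K+\Theta_1)$-negative and is not contracted over $U_0$. So \ref{M2} yields $(1-t)r<8t$, which fails for $\Theta$ close to $\Theta_0$.
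\end{proof}

\begin{proposition}\label{prop:cover}
Let $\Sigma\subseteq N^1(X)$ be a rational polyhedral cone, not necessarily pointed, with $p(\Sigma)\subseteq\overline{\Eff}(Z)$. Then $\Sigma\cap\overline{\Eff}(X)$ is a finite union of rational polyhedral cones, each of which lies in a Mori chamber.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:adjoint}, applied to generators of $\Sigma$, gives a rational polytope $\mathcal P$ of klt boundaries with $\Sigma=\RR_{\ge0}(K_X+\mathcal P)$. Let $f_j$ be the models from Lemma~\ref{lem:finite}, with $U$ a point. Let $\mathcal P_j$ be the set of $\Theta\in\mathcal P$ such that $f_j$ is $(K_X+\Theta)$-non-positive and $f_{j*}(K_X+\Theta)$ is nef. The first condition consists of finitely many rational linear inequalities, and it implies that $f_{j*}\Theta$ is klt. So $\mathcal P_j$ is a rational polytope by \ref{M2}. Lemma~\ref{lem:semiample}, applied to its vertices, shows $K_X+\mathcal P_j\subseteq\lambda(f_j)$. The cones over these polytopes cover $\Sigma\cap\overline{\Eff}(X)$.
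\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seven}]
(i) Every effective class and every rational pseudoeffective class lies in a rational polyhedral subcone of $\overline{\Eff}(X)$. By Proposition~\ref{prop:cover}, it lies in a Mori chamber. Given $L_1,\dots,L_r$, we can cover $\RR_{\ge0}^r$ by finitely many rational simplicial cones, each of which maps into one chamber. The part of the ring belonging to such a cone has a Veronese subring that is the section ring of finitely many semiample divisors on a model. So each part is finitely generated by Zariski's lemma~\cite[Lemma~2.8]{HK}, and hence so is the whole ring.

(ii) Apply Proposition~\ref{prop:cover} to $\Sigma:=p^{-1}(\Pi)$, with $\Pi$ as in \ref{Z1}. Let $\mathcal T$ be the finite set of all faces of the resulting cones. By Lemma~\ref{lem:gamma} and \ref{Z1}, every class in $\Mov(X)$ has a $\Gamma$-translate in the relative interior $\tau^\circ$ of some $\tau\in\mathcal T$. If $\tau\subseteq\lambda(g)$, then $g_*\tau$ consists of semiample classes, and those in its relative interior vanish on the same curves. So all rational classes in $\tau^\circ$ have the same ample model.

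By (i), every effective $\QQ$-divisor has the same ample model as a movable one. Hence the ample models form finitely many $\Gamma$-orbits. Since every model is an ample model, (ii) follows.

(iii) The cone $\Mov(X)$ meets each $\tau\in\mathcal T$ in a face. So the convex cone $\Mov(X)\cap\Sigma$ is rational polyhedral, and its translates cover $\Mov(X)$.

For the effective cone, fix a model $f\colon X\dashrightarrow X'$ with stabilizer $\Gamma_f\subseteq\Gamma$, and put $\mathcal A:=f^*\Amp(X')$. Suppose that a translate $\gamma\tau^\circ$ meets $\mathcal A$. Then it does so in a rational class. Hence $\gamma\tau\subseteq\Mov(X)$, and all rational classes in $\gamma\tau^\circ$ have ample model $f$. This means $\gamma\tau^\circ\subseteq\mathcal A$. If also $\gamma'\tau^\circ\subseteq\mathcal A$, then $\gamma'\gamma^{-1}\in\Gamma_f$. Choose one such translate for each $\tau$ that has one. Together they span a rational polyhedral cone in the closure of $\mathcal A$ whose $\Gamma_f$-translates cover $\mathcal A$.

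By Looijenga~\cite[Proposition-Definition~4.1]{Lo}, the convex hull of the rational points in the closure of $\mathcal A$ is then the union of the $\Gamma_f$-translates of a rational polyhedral cone. This hull is $f^*\SAmp(X')$ by Lemma~\ref{lem:semiample}. Adding the exceptional divisors of $f$, which $\Gamma_f$ permutes, we get a rational polyhedral cone whose $\Gamma_f$-translates cover $\lambda(f)$. Do this for one $f$ in each of the finitely many $\Gamma$-orbits. The sum of the resulting cones has the required property by (i). An extremal ray of $\Eff(X)$ is an extremal ray of one of its translates.
\end{proof}

\begin{remark}
By~\cite[Application~4.14]{Lo}, part (iii) yields rational polyhedral fundamental domains. So the movable and the effective cone conjectures hold for the pair $(\Mb7,\frac13B)$.
\end{remark}

\begin{corollary}\label{cor:infinite}
The $\PsAut(X)$-orbit of the chamber $\Nef(X)$ is infinite. Every big class lies in only finitely many Mori chambers.
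\end{corollary}

\begin{proof}
The Mori cone of $X$ is spanned by F-curves~\cite[Theorem~1.2]{KM}, so $\Nef(X)=\SAmp(X)$ by Lemma~\ref{lem:semiample}. The stabilizer of this chamber is $\Aut(X)=S_7$, while $\Gamma$ is infinite. A big class has a rational polyhedral neighbourhood in $\Eff(X)$. By Proposition~\ref{prop:cover}, finitely many chambers cover it. Any chamber containing the class meets this neighbourhood in a full-dimensional set, so it is one of them.
\end{proof}

\section{Small modifications of $\Mb n$ for $n\ge8$}\label{sec:eight}

In this section, we first construct small modifications of a line bundle over $X=\Mb7$, and then transplant them to $\Mb n$. Let $\psi:=\psi_7\in\Pic(X)$ be the cotangent class at the last point. It is nef and big.

\begin{lemma}\label{lem:negative}
For every $d_0>0$, there are $\gamma\in\PsAut(X)$ and an F-curve $C$ spanning an extremal ray of the Mori cone of $X$ such that $\gamma\psi\cdot C\le-d_0$.
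\end{lemma}

\begin{proof}
The stabilizer of $\psi$ permutes the finitely many chambers containing $\psi$. One of them is $\Nef(X)$, which has finite stabilizer. So the stabilizer of $\psi$ is finite, and its orbit is an infinite, hence unbounded, set of lattice points. Thus there is a non-zero limit $\xi=\lim\varepsilon_i\gamma_i\psi$ with positive $\varepsilon_i\to0$.

Suppose that the numbers $\gamma\psi\cdot C$ are bounded below. Then every translate of $\xi$ is nef. So the convex cone $\bigcap_\gamma\gamma\Nef(X)$ is non-zero. Averaging over $S_7$, we find a non-zero symmetric class in it. Such a nef class is big by~\cite[Theorem~1.3]{KM}. This contradicts Corollary~\ref{cor:infinite}.
\end{proof}

\begin{construction}\label{con:local}
Let $\Af:=\CC^6/\CC(1,\dots,1)$. For $I\subseteq\{1,\dots,6\}$ with $|I|\ge3$, let $\Af_I$ be the subspace on which the coordinates indexed by $I$ agree. The class $\psi$ defines Kapranov's morphism $X\to\PP(\Af)$, the iterated blow-up of the $\PP(\Af_I)$, see~\cite{Ka}. Let $V\subseteq X\times\Af$ be the pullback of the tautological line bundle, with projections $\pi\colon V\to X$ and $\nu\colon V\to\Af$.

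The morphism $\nu$ is projective and birational. Its exceptional divisors are $E_I:=\pi^{-1}(D_I)$ for $|I|\le5$, and the zero section $E_I$ for $|I|=6$. The valuation $\ord_{E_I}$ is the order of vanishing along $\Af_I$. The $E_I$ form a basis of $\Pic(V)=\pi^*\Pic(X)$. For an effective divisor $L$ on $X$, put
\[
\mathcal R(L):=\bigoplus_{m\ge0}H^0(V,m\pi^*L)=\bigoplus_{m,k\ge0}H^0(X,mL+k\psi),\qquad V_L:=\Proj\mathcal R(L),
\]
where $\Proj$ refers to the grading by $m$. By Theorem~\ref{thm:seven}(i), this ring is finitely generated. So $V_L$ is a normal variety, projective and birational over $\Af$.

If $L$ is interior to $\Mov(X)$, then $V\dashrightarrow V_L$ is an isomorphism in codimension one. Indeed, a multiple of $\pi^*L$ is then the sum of a $\nu$-very ample divisor and a divisor without fixed component, so no divisor is contracted. As for every birational ample model, the inverse contracts no divisor either.
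\end{construction}

\begin{proposition}\label{prop:local}
For every $d_0>0$, there is a divisor $L$ in the interior of $\Mov(X)$ such that $V_L$ is $\QQ$-factorial and has the following property. If $\ell$ is a positive integer and all $\ell E_I$ are Cartier along the fibre of $V_L$ over $0\in\Af$, then $\ell\ge d_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:negative}, there are a small modification $X\dashrightarrow X'$ with $X'\cong\Mb7$ and an extremal F-curve $C\subseteq X'$ with $d:=-\psi\cdot C\ge d_0$. Here we identify divisors and their sections on $X$ and $X'$. Let $O$ be the set of ample classes $N$ on $X'$ such that
\[
N+k(N)\,\psi,\qquad\text{where}\quad k(N):=\frac{N\cdot C}d,
\]
lies in the relative interior of the facet $\Nef(X')\cap C^\perp$. This is an open convex cone in $\Mov(X)$. It is non-empty, since it contains $N_0-\varepsilon\psi$ for $N_0$ in that relative interior and small $\varepsilon>0$.

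Choose linearly independent effective divisors $L_1,\dots,L_{42}\in O$. The ring $\bigoplus_mH^0(V,\pi^*\sum m_iL_i)$ is finitely generated by Theorem~\ref{thm:seven}(i). The varieties $V_L$ with $L\in\cone(L_1,\dots,L_{42})$ are the GIT-quotients of its spectrum by a $42$-dimensional torus. Take an integral $L$ in the interior of a maximal cone of the GIT-fan~\cite{BH}. Then $V_{L'}=V_L$ for all rational $L'$ near $L$. So all these $\pi^*L'$ are $\QQ$-Cartier on $V_L$, and $V_L$ is $\QQ$-factorial.

Let $\ell$ be as in the statement. The locus where some $\ell E_I$ is not Cartier is closed and invariant under the scaling action of $\CC^*$. Its image in $\Af$ is closed, invariant and misses $0$, so it is empty. Thus $\ell\Cl(V_L)\subseteq\Pic(V_L)$.

Choose a boundary divisor $D$ of $X'$ with $D\cdot C=1$, and put $N:=\ell D+rL$, where $r$ is a large and sufficiently divisible multiple of $d$. Then $N\in O$, and $\pi^*N$ is a globally generated line bundle on $V_L$. Hence $\mathcal R(N)$ is integral over the subring $\mathcal R'$ generated by the parts with $m\le1$.

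We claim that $k_0:=k(N)$ is an integer. Suppose it is not. An element of $\mathcal R'$ of bidegree $(m,mk_0)$ with $m>0$ is a sum of products of $m$ sections of divisors $N+k_i\psi$, where the integers $k_i$ have average $k_0$. In each product, some $k_i$ exceeds $k_0$. The corresponding divisor has negative degree on $C$, so its sections vanish on $C$. On the other hand, $N+k_0\psi$ is semiample on $X'$. So some multiple of it has a section $\sigma$ that does not vanish identically on $C$. This $\sigma$ satisfies a bihomogeneous monic equation over $\mathcal R'$. All non-leading coefficients vanish on $C$, and hence so does $\sigma$, a contradiction.

Thus $d$ divides $N\cdot C=\ell+rL\cdot C$. So $d$ divides $\ell$, and $\ell\ge d_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n\le5$ the dimension is at most two, and there is nothing to show. The case $n=6$ is~\cite[Theorem~1.1]{BKR} together with Remark~\ref{rem:six}. The case $n=7$ is Theorem~\ref{thm:seven}(ii) together with Corollary~\ref{cor:infinite}.

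Let $n\ge8$. Give the first six points weight $\frac16$ and the others weight $1$. The total weight $n-5$ exceeds $2$. So Hassett~\cite{Ha} provides a smooth projective moduli space $H$ of weighted stable curves and a birational morphism $\rho\colon\Mb n\to H$. The exceptional divisors of $\rho$ are the $D_I$ with $I\subseteq\{1,\dots,6\}$ and $|I|\ge3$. The valuation $\ord_{D_I}$ is the order of vanishing along the smooth locus $H_I$ where the points indexed by $I$ coincide.

The $H_I$ look locally like the $\Af_I$. To see this, fix $h\in H$. The six light points form clusters at smooth points of the corresponding curve. In each cluster, choose a reference point and a local fibre coordinate on the universal curve. The other points of the cluster move freely, so their coordinate differences from the reference points form part of a system of local coordinates at $h$. Match these with the corresponding differences at a point of $\Af$ with the same coincidences. Since $\dim H\ge5$, we obtain a neighbourhood $U$ of $h$ and a smooth morphism $\chi\colon U\to\Af$ with $\chi^{-1}(\Af_I)=H_I\cap U$ for all $I$.

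Given $d_0$, take $L$ as in Proposition~\ref{prop:local} and write $\pi^*L\sim-\sum c_IE_I$. Reading non-positive powers of an ideal as the unit ideal, we have
\[
\nu_*\mathcal O\bigl(-m\textstyle\sum c_IE_I\bigr)=\displaystyle\bigcap_I\mathcal I_{\Af_I}^{\,mc_I},\qquad
\mathcal J_m:=\rho_*\mathcal O\bigl(-m\textstyle\sum c_ID_I\bigr)=\displaystyle\bigcap_I\mathcal I_{H_I}^{\,mc_I}.
\]
Flat pullback commutes with powers and finite intersections of ideals. So the algebra $\bigoplus\mathcal J_m$ is finitely generated, and
\[
W:=\Proj_H\bigoplus_{m\ge0}\mathcal J_m
\]
is a projective variety that equals $U\times_\Af V_L$ over each $U$. In particular, $W$ is normal. Its exceptional divisors over $H$ are locally the pullbacks of the $E_I$, so they are exactly the $D_I$. Hence $\Mb n\dashrightarrow W$ is an isomorphism in codimension one. The group $\Cl(W)$ is generated by $\Pic(H)$ and the $D_I$, which are $\QQ$-Cartier because the $E_I$ are. So $W$ is a small $\QQ$-factorial modification.

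Let $\ell$ be the exponent of the finite group $\Cl(W)/\Pic(W)$. Take a point $h$ at which all six light points coincide, so that $\chi(h)=0$. The image of the smooth morphism $U\times_\Af V_L\to V_L$ contains the fibre over $0$, and being Cartier descends along smooth surjections. Thus all $\ell E_I$ are Cartier along that fibre, and $\ell\ge d_0$ by Proposition~\ref{prop:local}. Since $\ell$ depends only on the isomorphism class of $W$, there are infinitely many isomorphism classes, that is, infinitely many orbits of Mori chambers in $\Mov(\Mb n)$.
\end{proof}

\end{document}
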